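\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,esint}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\La}{\Delta}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
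\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Harnack inequality under a Ricci lower bound]{The critical ellipticity ratio for the parabolic Harnack inequality under a lower bound of the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study viscosity solutions of uniformly parabolic equations in nondivergence form on complete Riemannian manifolds of dimension $n\ge3$. Kim and Lee proved the Harnack inequality for them when the sectional curvature is bounded from below. We find the range of ellipticity constants $\lambda\le\Lambda$ in which a lower bound of the Ricci curvature is enough. There is an explicit number $\Theta_n$, with $\Theta_3=4$, $\Theta_4=3$ and $\Theta_n=1+2n^{-1/2}+O(n^{-1})$, such that the inequality holds if $\Lambda/\lambda<\Theta_n$ and fails if $\Lambda/\lambda>\Theta_n$. The counterexamples are stationary and have nonnegative Ricci curvature. Below the threshold we obtain the optimal growth of the Harnack constant and the optimal integrability of the source term. The single value $\Lambda/\lambda=\Theta_n$ is left open.
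\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper is about the curvature hypothesis in the Harnack inequality for nondivergent parabolic equations. Let $(M,g)$ be a smooth, complete, connected Riemannian manifold of dimension $n\ge3$. The model equation is
\begin{equation}\label{eq-main}
F(D^2u)-\p_tu=f\quad\text{in }M\times\R,
\end{equation}
where $D^2u$ is the Riemannian Hessian, $F(0)=0$, and $F$ is uniformly elliptic with constants $0<\lambda\le\Lambda$. No regularity of $F$ in $(x,t)$ is assumed.

In Euclidean space the Harnack inequality for \eqref{eq-main} goes back to Krylov and Safonov \cite{KS}. Cabr\'e \cite{Ca} proved the elliptic inequality on manifolds with nonnegative sectional curvature, and Wang and Zhang \cite{WZ} allowed a negative lower bound. Seick Kim \cite{K} replaced Cabr\'e's hypothesis by a condition on the distance function. It holds if Pucci's minimal operator is nonnegative on the curvature transforms $X\mapsto R(X,e)e$. For viscosity solutions under a condition of this type, see \cite{Ki}. When $\lambda<\Lambda$, such a condition does not follow from a bound of the Ricci curvature.

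The parabolic version of Kim's theorem is in \cite{KKL}. Kim and Lee \cite[Theorem 1.1]{KL} then treated viscosity solutions under the assumption $\Sec\ge-\kappa$. On balls of radius at most $R_0$, their estimate uses the $L^{n\theta+1}$ norm of $f$, where $\theta=1+\log_2\cosh(8\sqrt\kappa R_0)$, and their constant grows faster than $\exp(1+\kappa R_0^2)$. Recently Jeffres and Li \cite{JL} found explicit global inequalities for homogeneous invariant operators on closed manifolds, again under a sectional curvature bound. A Ricci bound is known to suffice for special equations, such as the heat equation \cite{LY} and the normalized $p$-Laplacian flow \cite{BGM,JL}. For general operators, Wang and Zhang \cite[Appendix]{WZ2} expected that it does not suffice once $\lambda\ne\Lambda$. We know of no earlier proof or counterexample for any ratio $\Lambda/\lambda>1$. We show that the answer changes at a critical ratio.

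Write $A:S=\tr(AS)$. Pucci's operators $\cM^-(S)$ and $\cM^+(S)$ are the minimum and the maximum of $A:S$ over symmetric $A$ with eigenvalues in $[\lambda,\Lambda]$. A smooth field of such endomorphisms is called \emph{admissible}.

\begin{definition}
As in \cite{KL}, $\cS_P^*(\lambda,\Lambda,f)$ is the class of continuous functions $u$ that satisfy, in the viscosity sense,
\[
\cM^-(D^2u)-\p_tu\le|f|\quad\text{and}\quad\cM^+(D^2u)-\p_tu\ge-|f|.
\]
\end{definition}

This class contains the viscosity solutions of \eqref{eq-main}. The critical ratio is
\begin{equation}\label{eq-Theta}
\Theta_n:=\frac{\omega_n+1}{\omega_n-1},\qquad
\omega_n:=\max_{j\in\{-n,-n+2,\dots,n\}}\frac{j+\sqrt{(n-1)(n^2-j^2)}}{n}.
\end{equation}
For example, $\Theta_3=4$, $\Theta_4=3$, $\Theta_5=8/3$ and $\Theta_9=2$. In general $n-\frac1{n-1}\le\omega_n^2\le n$. In our statements, $|Q|$ is the volume of $Q$, $\fint_Q=|Q|^{-1}\int_Q$, and $K_r(x,t)=B_r(x)\times(t-r^2,t]$.

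\begin{thm}[Parabolic Harnack inequality]\label{thm-PHI}
Let $\kappa\ge0$ and $p<\infty$, and assume one of the following:
\begin{enumerate}[(i)]
\item $\Ric\ge-(n-1)\kappa$, $\ \Lambda/\lambda<\Theta_n$, and $p>\frac{n+2}2$;
\item $\Sec\ge-\kappa$ and $p>n+1$.
\end{enumerate}
Let $R>0$, let $f$ be continuous, and let $u\in\cS_P^*(\lambda,\Lambda,f)$ be nonnegative in $K_{2R}(x_0,4R^2)$. Then
\begin{equation}\label{eq-PHI}
\sup_{K_R(x_0,2R^2)}u\le e^{C(1+\kappa R^2)}\left\{\inf_{K_R(x_0,4R^2)}u+R^2\Big(\fint_{K_{2R}(x_0,4R^2)}|f|^p\Big)^{1/p}\right\},
\end{equation}
where $C$ depends only on $n,\lambda,\Lambda$ and $p$.
\end{thm}

Case (i) is the main assertion. Case (ii) follows from \cite{KL} by a chain argument. The growth $e^{C\kappa R^2}$ and the range of $p$ in (i) are optimal; see Remark \ref{rmk-sharp}. So is the bound on the ellipticity ratio.

\begin{thm}[Failure above the critical ratio]\label{thm-fail}
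Let $n\ge3$ and $\Lambda/\lambda>\Theta_n$. For every $C_*>0$ there are a complete $n$-manifold with $\Ric\ge0$, an admissible field $A$, a ball $B_{2R}(x_0)$, and a smooth positive solution of $A:D^2u=0$ in this ball such that
\[
\sup_{B_R(x_0)}u\ge C_*\,u(x_0).
\]
\end{thm}

Thus, above $\Theta_n$, no elliptic or parabolic Harnack constant can depend only on $n,\lambda,\Lambda$ and the scale-invariant Ricci bound. We do not decide the case $\Lambda/\lambda=\Theta_n$.

The inequality $\Lambda/\lambda<\Theta_n$ is the condition of Cordes \cite{Co} for the Pucci class. Its use for $L^2$ estimates of the Hessian is classical \cite{MPS}, and Benatti and Violo \cite{BV} combined it with Bochner's formula for the $p$-Laplacian under Ricci bounds. The difficulty is to reach pointwise lower bounds without Hessian comparison, and hence without the usual barriers. We do this with an accretivity inequality (Proposition \ref{prop-expand}).

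The counterexamples are collapsed warped products whose fibres carry small, rapid oscillations. The oscillations produce a drift, and their cost in Ricci curvature is quadratic, as for high-frequency gravitational waves \cite{I}. For $n\le5$ we use Pucci's radial solutions \cite{Pu}. For $n\ge6$ we use a background related to that of Nabonnand \cite{N}, and a variant of the staircase laminates of \cite{F,CFM,AFS}.

Section \ref{sec-pre} collects facts on Riemannian geometry, viscosity solutions and the number $\Theta_n$. Theorem \ref{thm-PHI} is proved in Section \ref{sec-PHI}, and Theorem \ref{thm-fail} in Section \ref{sec-fail}.

\section{Preliminaries}\label{sec-pre}

\subsection{Riemannian geometry}

Let $d_x=d(x,\cdot)$, and assume $\Ric\ge-1$. The comparison theorems give
\[
|B_R(x)|\le(R/r)^ne^{C_nR}|B_r(x)|\quad(0<r<R),\qquad \La d_x^2\le C_n(1+d_x),
\]
the latter in the sense of distributions. By \cite[Theorem 3.1]{SC},
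\begin{equation}\label{eq-Sob}
\Big(\fint_{B_R}|\varphi|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\le C(n,R)\fint_{B_R}(|\D\varphi|^2+\varphi^2)\quad\text{for }\varphi\in W^{1,2}_0(B_R).
\end{equation}
By \cite[Theorem 6.33]{CC}, for $r<R$ there is a smooth $\phi:M\to[0,1]$, equal to $1$ on $B_r(x)$ and supported in $B_R(x)$, with $|\D\phi|+|\La\phi|\le C(n,r,R)$. We call $\phi$ a \emph{good cutoff} for $(B_r,B_R)$. Bochner's formula reads
\begin{equation}\label{eq-Boch}
\dv(D^2w\cdot\D w-\La w\,\D w)=|D^2w|^2-(\La w)^2+\Ric(\D w,\D w).
\end{equation}
Take $w=\phi$, multiply by $\varphi^2$, integrate by parts and absorb. This gives
\begin{equation}\label{eq-trace}
\int|D^2\phi|^2\varphi^2\le C(n,r,R)\int(|\D\varphi|^2+\varphi^2).
\end{equation}

We shall also use metrics $g_B+G$ on a product $B\times Y$, where $g_B$ is a metric on $B$ and $G$ is a family of metrics on $Y$ parametrized by $B$. For $e_i,e_j\in TB$ put $\Pi_i=\frac12G^{-1}e_i(G)$. For $v\in TY$, the Riccati and Codazzi equations give
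\begin{equation}\label{eq-fibred}
\begin{split}
\Ric(e_i,e_j)&=\Ric_B(e_i,e_j)-\big(D_B^2\log\sqrt{\det G}\big)(e_i,e_j)-\tr(\Pi_i\Pi_j),\\
\Ric(e_i,v)&=(\dv_G\Pi_i)(v)-v(\tr\Pi_i).
\end{split}
\end{equation}
The Hessian of a function $u$ on $B$ is block diagonal. Its blocks are $D_B^2u$ and $\sum_i(e_iu)\Pi_i$, where $\{e_i\}$ is orthonormal.

\subsection{Viscosity solutions}

The next lemma reduces our estimates to smooth functions and linear operators.

\begin{lemma}\label{lem-approx}
Let $u,f$ be continuous, and let $\cM^-(D^2u)-\p_tu\le f$ in the viscosity sense in $\Omega\times(T_0,T_1]$. On any compact subcylinder there are smooth $u_k\to u$ uniformly, and admissible fields $A_k(x,t)$, such that
\[
(A_k:D^2u_k-\p_tu_k-f)^+\to0\quad\text{in }L^q\text{ for all }q<\infty.
\]
\end{lemma}

\begin{proof}
A compact region of $M$ embeds isometrically in a closed manifold. So the results of \cite[Section 3]{KL}, which assume some lower bound of $\Sec$, are available. By \cite[Lemmas 3.1 and 3.6]{KL}, the inf-convolutions $u_\ve$ converge uniformly to $u$, and $\cM^-(D^2u_\ve)-\p_tu_\ve\le f+o(1)$ a.e. By \cite[Lemma 3.2]{KL}, $u_\ve$ is a uniform limit of smooth $w_k$, with $D^2w_k$ bounded above, $\p_tw_k$ bounded, and a.e.\ convergence of both. Dominated convergence and a diagonal sequence give the claim with $\cM^-(D^2u_k)$ in place of $A_k:D^2u_k$. A partition of unity then gives $A_k$ with $A_k:D^2u_k\le\cM^-(D^2u_k)+1/k$.
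\end{proof}

Changing the sign of $u$ gives the corresponding statement for subsolutions.

\subsection{The Cordes condition}

Put $\Theta=\Lambda/\lambda$ and $Q(S)=|S|^2-(\tr S)^2$, where $|S|$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{lem-Cordes}
\begin{enumerate}[(a)]
\item If $\Theta<\Theta_n$, there is $c>0$ such that $n(c^2+|A|^2)<(c+\tr A)^2$ for all symmetric $A$ with eigenvalues in $[\lambda,\Lambda]$.
\item If $n\le5$, then $\Theta_n=2(n-1)/(n-2)$.
\item If $n\ge6$, there are $k,l\ge2$ with $k+l=n$ such that the following holds for all $\Theta>\Theta_n$ close to $\Theta_n$. The matrix $S^*$ with $k$ eigenvalues $\Theta/k$ and $l$ eigenvalues $-1/l$ satisfies $\cM^-(S^*)=0$ and $Q(S^*)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_j(\omega)=(\omega-j)^2-(n-1)(n-\omega^2)$, with $j$ as in \eqref{eq-Theta}. The fraction in \eqref{eq-Theta} is the larger root of $D_j$. Hence $D_j(\omega_n)\ge0$ for all $j$, with equality for a maximizer $j_*$. So $j_*$ is an index nearest to $\omega_n$, and $e:=\omega_n-j_*$ satisfies
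\[
|e|\le1,\qquad\omega_n^2=n-\frac{e^2}{n-1}.
\]
For $n=3,4,5,6$ one finds $j_*=1,2,3,2$ and $\omega_n=\frac53,\,2,\,\frac{11}5,\,\frac{1+2\sqrt{10}}3$. This gives (b).

We claim that $|e|\le1-1/n$. For $n\le6$ this follows from the values above. For $n\ge7$, suppose not. Then an integer $j'\not\equiv n\pmod 2$ lies within $1/n$ of $\omega_n$, and
\[
1\le|j'^2-n|\le\frac2{\sqrt n}+\frac1{n^2}+\frac1{n-1}<1,
\]
a contradiction.

Let $A$ have $k$ eigenvalues $\omega_n-1$ and $l=n-k$ eigenvalues $\omega_n+1$, and put $j=k-l$. Then $\tr A=n\omega_n-j$ and $(\tr A)^2-(n-1)|A|^2=D_j(\omega_n)$. With $c=(n\omega_n-j_*)/(n-1)$ we obtain
\begin{align*}
(n-1)\{(c+\tr A)^2-n(c^2+|A|^2)\}&=nD_j(\omega_n)-(j-j_*)^2\\
&=(j-j_*)\{(n-1)(j-j_*)-2ne\}.
\end{align*}
This is nonnegative by the claim, since $j-j_*$ is even. The function $\sqrt{n(c^2+|A|^2)}-c-\tr A$ is strictly convex in the eigenvalues. It is therefore negative in the open cube $(\omega_n-1,\omega_n+1)^n$. If $\Theta<\Theta_n$, this cube contains a multiple of $[\lambda,\Lambda]^n$, and (a) follows.

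For (c), take $k-l=j_*$. As $0\le j_*\le\sqrt n+1<n-2$, we have $k\ge l\ge2$. Clearly $\cM^-(S^*)=0$. With $\omega=\frac{\Theta+1}{\Theta-1}$, a computation gives $kl(\omega-1)^2Q(S^*)=D_{j_*}(\omega)$. This is negative for $\omega$ slightly less than $\omega_n$.
\end{proof}

\section{Parabolic Harnack inequality}\label{sec-PHI}

Until the last step of the proof of Theorem \ref{thm-PHI}, we assume $\Theta<\Theta_n$, $p>(n+2)/2$ and $\Ric\ge-1$. A constant is \emph{uniform} if it depends only on $n,\lambda,\Lambda,p$. We rescale time so that $c=1$ in Lemma \ref{lem-Cordes}(a). Balls are centered at $x_0$ unless stated otherwise, and the volume is normalized by $|B_1|=1$.

\subsection{A priori estimates}

Let $A(x,t)$ be admissible on $M\times\R$, and put
\[
\cL=\p_t-A:D^2,\qquad\cH=\p_t-\La,\qquad X(w)=\big((\p_tw)^2+|D^2w|^2\big)^{1/2}.
\]
The function $\gamma=(1+\tr A)/(1+|A|^2)$ lies between two positive uniform constants. Moreover,
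\[
(1-\gamma)^2+|I-\gamma A|^2=n+1-\frac{(1+\tr A)^2}{1+|A|^2}\le\delta^2
\]
for a uniform $\delta<1$. Hence
\begin{equation}\label{eq-near}
|\cH w-\gamma\cL w|\le\delta X(w).
\end{equation}

Let $F$ be a bounded measurable function with bounded support in $M\times[0,T]$. We denote by $GF$ the limit of the solutions of $\cL w=F$ with zero initial and lateral data, on an exhaustion of $M$ by smooth domains. It is bounded and belongs to $W^{2,1}_{q,\rm loc}$ for all $q<\infty$. If $F\ge0$, it is the least nonnegative supersolution.

\begin{lemma}\label{lem-energy}
There are uniform constants $k_0,\mu,C$ such that $w=GF$ and $\varpi=e^{-k_0d_{x_0}-\mu t}$ satisfy
\begin{gather}
\int\varpi\big(X(w)^2+|\D w|^2\big)\le C\int\varpi F^2,\label{eq-W22}\\
\int\varpi\gamma^2F^2\le2\int\varpi\gamma F\,\cH w,\label{eq-accr}
\end{gather}
where the integrals are over $M\times(0,T)$.
\end{lemma}

\begin{proof}
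Write $X=X(w)$ and $V=D^2w\cdot\D w-\La w\,\D w+2\p_tw\,\D w$. By \eqref{eq-Boch},
\[
(\cH w)^2=X^2+\Ric(\D w,\D w)+\p_t|\D w|^2-\dv V
\]
in the sense of distributions. Squaring \eqref{eq-near}, we get
\begin{equation}\label{eq-pointwise}
(1-\delta^2)X^2+\gamma^2F^2+\p_t|\D w|^2\le2\gamma F\,\cH w+|\D w|^2+\dv V,
\end{equation}
with $|V|\le CX|\D w|$. Choose $k_0$ so that $\int\varpi<\infty$. Let $\zeta:M\to[0,1]$ have compact support and $|\D\zeta|\le1$. Testing \eqref{eq-pointwise} with $\varpi\zeta^4$, and integrating $\varpi\zeta^2|\D w|^2$ by parts, we find
\begin{gather*}
\int\varpi\zeta^4X^2\le C\int\varpi(F^2+\zeta^2|\D w|^2),\\
\int\varpi\zeta^2|\D w|^2\le C\int\varpi(\zeta^2|w|X+w^2).
\end{gather*}
Since $w$ is bounded, it follows that $\int\varpi(X^2+|\D w|^2)<\infty$. We may now test \eqref{eq-pointwise} with $\varpi$ itself. The time derivative contributes at least $\mu\int\varpi|\D w|^2$. For large $\mu$ this yields
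\[
\int\varpi\Big(\frac{1-\delta^2}2X^2+\gamma^2F^2+|\D w|^2\Big)\le2\int\varpi\gamma F\,\cH w.
\]
Both assertions follow, since $|\cH w|\le CX$.
\end{proof}

The following lemma takes the place of the Aleksandrov--Bakelman--Pucci estimate. Part (b) compensates for the lack of a pointwise bound on $D^2\phi$.

\begin{lemma}\label{lem-max}
Let $L\ge1$ and $0<T\le L$.
\begin{enumerate}[(a)]
\item If $F\ge0$ is supported in $\overline B_L\times[0,T]$, then $GF\le C_L\|F\|_p$.
\item If $\phi$ is a good cutoff for $(B_{1/2},B_1)$, then $G|D^2\phi|\le C_LT^{1/n}$ on $M\times[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=\frac n{n-2}$ and $q=4a-2=\frac{2(n+2)}{n-2}$. Let $v$ be bounded and vanish for $t=0$ and outside $B_{2L}$. Set $[v]=\|\p_tv\|_2+\|\La v\|_2$, $\varphi=|v|^a$, and
\[
\mathcal E=\sup_t\int_M\varphi^2+\int_0^T\!\!\int_M(|\D\varphi|^2+\varphi^2).
\]
Integration in $t$, and by parts in $x$, gives
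\[
\mathcal E\le C\int|v|^{2a-1}(|\p_tv|+|\La v|)\le C\|v\|_q^{2a-1}[v].
\]
By \eqref{eq-Sob} and H\"older's inequality, $\|v\|_q^{2a}=\|\varphi\|_{2+4/n}^2\le C\mathcal E$. Thus $\|v\|_q\le C[v]$ and $\mathcal E\le C[v]^{2a}$. Consequently
\begin{equation}\label{eq-Fs}
\int F^2|v|^s\le B[v]^s
\end{equation}
for some $s>2$. In case (a), H\"older's inequality gives this with $s=q(1-2/p)$ and $B=C\|F\|_p^2$. In case (b), where $F=|D^2\phi|$, \eqref{eq-trace} gives it with $s=2a$ and $B=C$.

Let $w=GF$, $F_k=F1_{\{w>k\}}$ and $y(k)=\|F_k\|_2^2$ for $k\ge0$. The maximum principle on the exhausting domains shows that $w-k\le GF_k$. Apply \eqref{eq-Fs} to the product of $GF_k$ and a good cutoff for $(B_L,B_{2L})$. By \eqref{eq-W22},
\[
y(h)\le CB(h-k)^{-s}y(k)^{s/2}\quad\text{for }h>k.
\]
Stampacchia's iteration \cite[Lemme 4.1]{St} gives $y(k)=0$ for $k=CB^{1/s}y(0)^{1/2-1/s}$. For this $k$ we have $F_k=0$, and so $w\le k$. Finally, $y(0)\le C\|F\|_p^2$ in case (a), and $y(0)\le CT$ in case (b).
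\end{proof}

\begin{lemma}\label{lem-sub}
Let $v$ be smooth with $\cL v\le f$ in the closed cylinder under consideration.
\begin{enumerate}[(a)]
\item On $B_1\times[0,T]$ with $T\le1$, suppose $v(\cdot,0)\le0$. Then
\[
v\le CT^{1/n}\sup v^++C\|f\|_p\quad\text{in }B_{1/2}\times[0,T].
\]
\item On $K_r(z)$ with $r\le1$, we have for every $\theta>0$
\[
v(z)\le\theta\sup_{K_r(z)}v^++C_\theta\Big(\fint_{K_r(z)}(v^+)^p+|r^2f|^p\Big)^{1/p}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $m=\sup v^+$, and let $\phi$ be as in Lemma \ref{lem-max}(b). The maximum principle gives $v\le m(1-\phi)+G(Cm|D^2\phi|+|f|)$. Now use Lemma \ref{lem-max}.

(b) By scaling and translation, let $r=1$ and $z=(x_0,T)$, where $CT^{1/n}\le\theta$. Apply (a) to $tv/T$, which satisfies $\cL(tv/T)\le v^+/T+|f|$.
\end{proof}

\subsection{Expansion of positivity}

The idea of the next proof is as follows. By \eqref{eq-accr}, a source placed on the set where a solution $u$ is not small forces a definite heat flux out of that set. By \eqref{eq-W22}, this flux cannot cross many consecutive small levels of $u$.

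\begin{prop}\label{prop-expand}
For each $T\ge10$ there are $L,c>0$, depending only on $T,n,\lambda,\Lambda,p$, with the following property. Let $\Ric\ge-L^{-2}$ and $T'\le T$. Let $U\ge0$ be smooth, with $\cL U\ge0$ in $\overline B_L\times[0,T']$ and $U(\cdot,0)\ge1$ in $B_1$. Then $U\ge c$ in $B_2\times[\frac12,T']$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $T$, but not on $L$. Let $\phi$ be a good cutoff for $(B_{1/2},B_1)$, and put $u=\phi-G(\cL\phi)$ on $M\times[0,T]$. Then $\cL u=0$, $u(\cdot,0)=\phi$ and $0\le u\le1$. By Lemma \ref{lem-max}(b), there is a uniform $t_1\in(0,\frac18]$ such that
\[
u\ge\tfrac12\quad\text{on }\Sigma:=B_{1/2}\times[0,t_1].
\]
By \eqref{eq-trace} and \eqref{eq-W22}, $\|X(u)\|_{L^2(B_6\times(0,T))}\le C$.

Fix a smooth domain $B_4\subset\Omega\subset B_5$, and put $\Omega_T=\Omega\times(0,T)$. We shall use the bound
\begin{equation}\label{eq-L4}
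\int_{\Omega_T\cap\{u<2s\}}|\D u|^4\le Cs^2\quad\text{for }0<s<1.
\end{equation}
To see it, let $\zeta$ be a cutoff for $(B_5,B_6)$ and $J=\int_{\{u<2s\}}\zeta^4|\D u|^4$. Then
\[
J=\int(2s-u)^+\dv(\zeta^4|\D u|^2\D u)\le Cs(J^{1/2}+J^{3/4}),
\]
which implies \eqref{eq-L4}.

\emph{Claim.} For each $\eta>0$ there is $\ve_*>0$, depending only on $\eta,T$ and uniform constants, such that $Z=\{u<\ve_*\}\cap(B_3\times[\frac14,T])$ has $|Z|<\eta$.

Suppose $|Z|\ge\eta$. Let $\psi$ solve $-\p_t\psi-\La\psi=1_Z$ in $\Omega_T$, with $\psi=0$ on $\p\Omega$ and at $t=T$. Then $0\le\psi\le T$ and $\|\D\psi\|_2\le C$. On the lateral boundary, $\p_\nu\psi\le0$ and $\int|\p_\nu\psi|\le|Z|\le C$.

The Dirichlet heat flow of $1_{B_{1/2}}$ in $\Omega$ is at least $c$ on $B_3\times[\frac18,T]$. Indeed, take a smooth nondecreasing $\rho(t)\le16$ with $\rho(0)=\frac14$ and $\rho(\frac18)\ge10$. By Laplacian comparison, $e^{-Ct}\{(1-d_{x_0}^2/\rho)^+\}^2$ is a subsolution of the heat equation for large $C$. By symmetry of the heat kernel, it follows that
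\begin{equation}\label{eq-psi}
\int_\Sigma\psi\ge c\eta.
\end{equation}

Let $0<2s\le\ve\le\frac14$, and put
\[
P=\{u>\ve\}\cap\Omega_T,\qquad F=\frac{\psi1_P}{\varpi\gamma},\qquad w=GF.
\]
Since $F\le Cu/\ve$ and $\cL(tu)=u$, we have $0\le w\le Cu/\ve$. By \eqref{eq-W22}, $\|\cH w\|_{L^2(\Omega_T)}\le C$. By \eqref{eq-accr} and \eqref{eq-psi},
\begin{equation}\label{eq-flux1}
\int_P\psi\,\cH w\ge\frac12\int_\Sigma\psi^2\ge c\eta^2.
\end{equation}
On the other hand, Green's formula gives
\begin{equation}\label{eq-flux2}
\int_{\Omega_T}\psi\,\cH w\le\int_Zw\le C\ve_*/\ve.
\end{equation}

Write $\fm(a,b)=|\{a<u\le b\}\cap\Omega_T|$. Let $\beta=\beta_0(u/s)$, where $\beta_0:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Green's formula again gives
\[
\int_{\Omega_T}\psi\beta\,\cH w=\int_Zw\beta+\int_{\p\Omega\times(0,T)}w\beta\,\p_\nu\psi
-\int_{\Omega_T}w\{\psi(\p_t\beta+\La\beta)+2\langle\D\psi,\D\beta\rangle\}.
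\]
We have $w\le Cs/\ve$ on the support of $\beta$. Hence, by \eqref{eq-L4},
\begin{equation}\label{eq-flux3}
\begin{split}
-\int_{\Omega_T}\psi\beta\,\cH w&\le\frac{Cs}\ve+\frac C\ve\int_{\Omega_T\cap\{s<u<2s\}}\Big(X(u)+\frac{|\D u|^2}s+|\D\psi||\D u|\Big)\\
&\le\frac C\ve\big(\fm(s,2s)^{1/2}+s^{1/2}\big).
\end{split}
\end{equation}
The function $1-1_P-\beta$ vanishes outside $\{s<u\le\ve\}$. So \eqref{eq-flux1}--\eqref{eq-flux3} imply
\begin{equation}\label{eq-flux}
c\eta^2\le\frac{C\ve_*}\ve+C\fm(s,\ve)^{1/2}+\frac C\ve\big(\fm(s,2s)^{1/2}+s^{1/2}\big).
\end{equation}

We now choose the levels. Among $N$ consecutive dyadic values of $s$, one has $\fm(s,2s)\le C/N$. Thus, given $\ve_i$, there is $\ve_{i+1}>0$, depending only on $\ve_i,\eta$ and the constants, with this property: for $\ve=\ve_i$, the last term of \eqref{eq-flux} is at most $c\eta^2/4$ for some $s\in[\ve_{i+1},\ve_i/2]$. Start from $\ve_0=\frac14$. For some $i<N$ we have $\fm(\ve_{i+1},\ve_i)\le C/N$. If $N=N(\eta)$ is large, the middle term is then also at most $c\eta^2/4$. Therefore $c\eta^2\le2C\ve_*/\ve_N$, which is false for small $\ve_*$. This proves the claim.

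Apply Lemma \ref{lem-sub}(b) to $\ve_*-u$, with $r=\frac12$, $\theta=\frac14$ and $\eta$ small. We get $u\ge\ve_*/2$ in $B_2\times[\frac12,T]$. Finally, apply Lemma \ref{lem-sub}(a) at the scale $L$ to $u-U$. It gives $u-U\le C(T/L^2)^{1/n}$ in $B_{L/2}\times[0,T']$. This is less than $\ve_*/4$ for large $L$.
\end{proof}

The weak Harnack inequality now follows from the covering argument of Krylov and Safonov \cite{KS}. We use stacked cylinders, as in \cite{IS}.

\begin{prop}\label{prop-weak}
There are uniform constants $L,C$ and $q_0\in(0,1)$ with the following property. Let $\Ric\ge-L^{-2}$, and let $U\ge0$ be smooth with $\cL U\ge-f$ in $\overline B_L\times[-3,40]$. If $d(x_0,y)\le1$, then
\[
\|U\|_{L^{q_0}(K_1(x_0,0))}\le C\{U(y,40)+\|f\|_p\}.
\]
\end{prop}

\begin{proof}
We take $L$ so large that all uses of Proposition \ref{prop-expand} below are allowed. Add to $U$ the solution of $\cL w=f^+$ starting from zero at $t=-3$. By Lemma \ref{lem-max}(a), this reduces the proof to the case $f=0$. We may also assume $U(y,40)\le1$.

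Let $D_\rho=B_\rho\times(-\rho,\rho)$. For $z=(x,t)\in D_2$ and $r\le1$, put $Q_r(z)=B_r(x)\times(t-\frac{r^2}2,t+\frac{r^2}2)$. Call this cylinder \emph{$s$-dense} if $\{U>s\}$ fills at least the fraction $1-\ve_1$ of it. For a small uniform $\ve_1$, Lemma \ref{lem-sub}(b) applied to $s-U$ shows that then $U\ge s/2$ on $B_{r/2}(x)$ at the time $t'=t+3r^2/8$. This has two consequences.

First, apply Proposition \ref{prop-expand} $k$ times with $T=10$. We get $U\ge c^ks/2$ on $B_{2^{k-1}r}(x)$ after any delay between $\frac1{24}(4^k-1)r^2$ and $\frac56(4^k-1)r^2$. Take the least $k$ for which the upper limit is at least $40-t'$. Then $3<2^{k-1}r\le C$, and so $1\ge U(y,40)\ge csr^N$ for a uniform $N$. Thus an $s$-dense cylinder has $r\le Cs^{-1/N}$.

Second, for each integer $m$ there is $H=H(m)\ge2$ such that $U>s/H$ on the stack
\[
Q_r^m(z)=B_r(x)\times\big(t+\tfrac{r^2}2,\,t+\tfrac{r^2}2+mr^2\big),
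\]
provided that it lies in $D_2$.

Put $r_k=CH^{-k/N}$, $\rho_k=1+(m+1)\sum_{i>k}r_i$, and $E_k=\{U>H^k\}\cap D_{\rho_k}$. Let $k$ be so large that $\rho_k\le2$. For $z\in E_{k+1}$, the density of $\{U>H^{k+1}\}$ in $Q_r(z)$ is $1$ for small $r$ and less than $1-\ve_1$ for $r=1$. So it equals $1-\ve_1$ for some $r_z$, and $r_z\le r_{k+1}$. The stacks $Q^m_{r_z}(z)$ lie in $E_k$. Let $\mathcal D=\bigcup_zQ_{r_z}(z)$. Vitali's lemma and volume doubling give $|\mathcal D\setminus E_{k+1}|\ge c_1|\mathcal D|$, with $c_1$ independent of $m$.

For any family of intervals, $|\bigcup(a_i-h_i,a_i)|\le\frac{m+1}m|\bigcup(a_i,a_i+mh_i)|$. This is seen by considering each component of the second union. Applying it for each fixed $x$, we find
\[
|E_{k+1}|\le(1-c_1)|\mathcal D|\le(1-c_1)\frac{m+1}m|E_k|.
\]
Fix $m$ so that the last factor in front of $|E_k|$ is less than $1$. Then $|\{U>s\}\cap D_1|$ decays like a power of $s$, which proves the proposition.
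\end{proof}

\subsection{Harnack inequality for viscosity solutions}

\begin{proof}[Proof of Theorem \ref{thm-PHI}]
We first show that there are uniform constants $\tau,L,C$ with the following property. If $\kappa r^2\le L^{-2}$, $d(x,y)\le r$, and $u\in\cS_P^*(\lambda,\Lambda,f)$ is nonnegative in $K=B_{Lr}(x)\times(t-Lr^2,t+\tau r^2]$, then
\begin{equation}\label{eq-local}
u(x,t)\le C\Big\{u(y,t+\tau r^2)+r^2\Big(\fint_K|f|^p\Big)^{1/p}\Big\}.
\end{equation}

In case (i), we may assume $r=1$, $(x,t)=(x_0,0)$, and $\tau=40$ in the rescaled time. By Lemma \ref{lem-approx}, both Lemma \ref{lem-sub}(b) and Proposition \ref{prop-weak} hold for $u$. Put $\mathcal Z=u(y,40)+\|f\|_p$. By Young's inequality, the $L^p$ mean of $u$ is at most a small multiple of $\sup u$ plus a multiple of the $L^{q_0}$ mean. Hence, whenever $K_\rho(z)\subset K_1(x_0,0)$,
\[
u(z)\le2\theta\sup_{K_\rho(z)}u+C_\theta\rho^{-N}\mathcal Z,\qquad N=(n+2)/q_0.
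\]
Take $2\theta=2^{-N-1}$, $\rho_i=2^{-i-2}$ and $z_0=(x_0,0)$. Let $z_{i+1}$ be a maximum point of $u$ in the closure of $K_{\rho_i}(z_i)$. Iteration gives $u(z_0)\le C\mathcal Z\sum_i2^{-i}$, which is \eqref{eq-local}.

In case (ii), we have $\Sec\ge-(Lr)^{-2}$. Apply \cite[Theorem 1.1]{KL} with $R=R_0=2r$. Its exponent is $n+1+n\log_2\cosh(16/L)$, which is at most $p$ for large $L$. This gives \eqref{eq-local} with $\tau=8$.

Now let $(x,t)\in K_R(x_0,2R^2)$ and $(y,s)\in K_R(x_0,4R^2)$, so that $R^2<s-t<3R^2$. Join $x$ to $y$ through $x_0$ by a curve in $B_R(x_0)$ of length less than $2R$. Take an integer $N$ comparable to $C_1(1+\kappa R^2)$, and define $r$ by $N\tau r^2=s-t$. If $C_1$ is a large uniform constant, then
\[
2R/N\le r,\qquad\kappa r^2\le L^{-2},\qquad Lr\le R/2,\qquad Lr^2\le R^2/2.
\]
So we may apply \eqref{eq-local} $N$ times along the curve. Each cylinder $K$ that occurs lies in $K_{2R}(x_0,4R^2)$, and $|K_{2R}(x_0,4R^2)|\le e^{CN}|K|$ by volume comparison. This proves \eqref{eq-PHI}.
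\end{proof}

\begin{remark}\label{rmk-sharp}
In the half-space model of the hyperbolic space of curvature $-\kappa$, the function $x_n^{(n-1)/2}e^{-\lambda(n-1)^2\kappa t/4}$ solves $\p_tu=\lambda\La u$. So the constant in \eqref{eq-PHI} is at least $e^{\lambda(n-1)^2\kappa R^2/2}$. The estimate fails for $p=(n+2)/2$ already for the Euclidean heat equation, whose kernel is not locally in $L^{(n+2)/n}$.

If $u$ and $f$ do not depend on $t$, then $C(1+\sqrt\kappa R)$ applications of \eqref{eq-local} suffice. This gives the elliptic Harnack inequality under (i) or (ii), with the constant $e^{C(1+\sqrt\kappa R)}$.
\end{remark}

\section{Failure of the Harnack inequality above the critical ratio}\label{sec-fail}

In this section $\Theta>\Theta_n$. Decreasing $\Lambda$ if necessary, we assume that $\Theta$ is close to $\Theta_n$. We first solve a problem on a compact manifold, and then place many small copies of the solution in a warped product.

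\subsection{Cells}

Let $b=1$ if $n\le5$ and $b=2$ if $n\ge6$, and put $m=n-b$. When $b=1$, everything that refers to the second base direction is to be omitted. Let $\T=\R/2\pi\mathbb Z$, and let $(Y,g_Y)$ be a closed $m$-manifold with $\Ric_Y>0$. On $\cN=\T^b\times Y$ we use the metrics
\[
\hat g_\ell=d\zeta_1^2+\ell^2d\zeta_2^2+g_Y,\qquad\ell>0.
\]
Tensors are written in orthonormal frames that begin with $e_1=\p_{\zeta_1}$ and $e_2=\ell^{-1}\p_{\zeta_2}$.

\begin{definition}
A \emph{cell} consists of $Y$, a smooth field $\Gamma$ on $\cN$ of trace-free symmetric endomorphisms of $TY$, and an admissible field $A$ on $\cN$. For $i,j\le b$ we put
\[
W_i=e_i\Gamma,\qquad\fc_{ij}=\tr(W_iW_j)+\Ric_Y^{-1}(\dv_YW_i,\dv_YW_j).
\]
\end{definition}

By the maximum principle and the Fredholm alternative, $A:D^2$ has a unique invariant probability measure on $(\cN,\hat g_\ell)$, and its density is smooth and positive. We denote the mean for this measure by $\av{\cdot}$. The equation $A:D^2V=F$ is solvable if and only if $\av F=0$. The solution with zero average depends smoothly on parameters.

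\begin{lemma}\label{lem-mean}
Let $Z$ be a continuous field of symmetric endomorphisms, and let $U$ be semiconcave on $\cN$. Then
\[
\av{A:Z}\le C\,\big\|\big(A:(Z+D^2U)\big)^+\big\|_{L^n(\cN)}.
\]
The constant does not depend on $A$, and is locally uniform in $\ell$.
\end{lemma}

\begin{proof}
The singular part of the distributional Hessian of $U$ is nonpositive, so $\av{A:D^2U}\ge0$. It remains to show that $\av F\le C\|F\|_{L^n}$ for smooth $F\ge0$. Solve $A:D^2V=F-\av F$, and take a coordinate ball $\{|y|\le r_0\}$ centered at a minimum point of $V$. For a small $c$ independent of $A$, the function $\tilde V=V+c\av F|y|^2$ satisfies $A:D^2\tilde V\le F$. Its boundary values exceed $\tilde V(0)$ by at least $c\av Fr_0^2$. The Euclidean estimate of Aleksandrov \cite[Theorem 9.1]{GT} finishes the proof.
\end{proof}

\subsection{Cells in dimensions three to five}

Here an arbitrarily large drift can be produced at an arbitrarily small cost.

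\begin{prop}\label{prop-low}
Let $n\le5$. For all $\alpha,\eta>0$ there is a cell with
\[
\av{A:W_1}\le-\alpha,\qquad\fint_\cN\fc_{11}\le\eta.
\]
Moreover, $Y=S^m$, and $g_Y$ is joined to the round metric by a smooth path of metrics with positive Ricci curvature.
\end{prop}

\begin{proof}
By Lemma \ref{lem-Cordes}(b), we can fix $d$ with $1+(n-1)/\Theta<d<n/2$. For small $\sigma>0$, let
\[
g_Y=ds^2+\xi(s)^2g_{S^{m-1}},\qquad\xi(s)=\tfrac12\big(\sin s+\sigma\tanh(\sigma^{-1}\sin s)\big),\quad0\le s\le\pi.
\]
The sectional curvatures lie between $-\xi''/\xi$ and $(1-\xi'^2)/\xi^2$. They are positive, and at least $c\sigma^{-2}$ for $s\le\sigma$. Linear interpolation between $\xi$ and $\sin s$ gives the required path. Constants below are independent of $\sigma$. The volume of $Y$ is bounded below, and the region $\{s\le\sigma\}$ has bounded geometry at the scale $\sigma$.

Let $\rho$ be the distance in $\cN$ from the point $\zeta_1=s=0$. Since $\Sec\ge0$, we have $D^2\rho\le(\hat g-d\rho^2)/\rho$ a.e. Let $U=\Psi(\rho)$, where
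\[
\Psi'(\rho)=\begin{cases}4^{n+1}\sigma^{-d}\rho,&\rho\le\sigma/4,\\
\sigma^{1-d}(\sigma/\rho)^n,&\sigma/4\le\rho\le\sigma,\\
\rho^{1-d},&\rho\ge\sigma.\end{cases}
\]
This function is semiconcave. On $\{s\le\sigma\}\subset Y$, choose a field $\Xi$ with eigenvalues $1,-1,0,\dots,0$ and $|\D\Xi|\le C/\sigma$. Put
\[
\Gamma=C_1\sigma^{-d}\zeta_1\chi(\rho/\sigma)\,\Xi,
\]
where $\chi$ is a cutoff supported in $[0,1)$ and equal to $1$ on $[0,\frac14]$. We estimate $\cM^-(D^2U+W_1)$ a.e.\ in three regions.
\begin{itemize}
\item For $\rho>\sigma$ we have $W_1=0$, and it is at most $\rho^{-d}\{\Lambda(1-d)+\lambda(n-1)\}\le-c$.
\item For $\sigma/4<\rho<\sigma$ it is at most $\lambda\La U\le-\lambda\sigma^{-d}$, since $W_1$ is trace-free.
\item For $\rho<\sigma/4$ it is at most $\{C-(\Lambda-\lambda)C_1\}\sigma^{-d}\le-\sigma^{-d}$, once $C_1$ is fixed large.
\end{itemize}
Thus $A_0:(D^2U+W_1+cI)\le0$ a.e.\ for a measurable field $A_0$ with eigenvalues in $[\lambda,\Lambda]$ and a smaller $c>0$. Approximate $A_0$ a.e.\ by admissible fields. Since $D^2U$ is bounded above, Lemma \ref{lem-mean} and dominated convergence give an admissible $A$ with $\av{A:W_1}\le-c\lambda$.

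We have $|W_1|+\sigma|\dv_YW_1|\le C\sigma^{-d}$ on $\{\rho\le\sigma\}$. Hence $\fint\fc_{11}\le C\sigma^{n-2d}$. Multiply $\Gamma$ by $\alpha/(c\lambda)$, and take $\sigma$ small.
\end{proof}

\subsection{Cells in dimensions at least six}

Let $n\ge6$, so that $m=n-2$. We identify diagonal matrices with vectors in $\R^n$, and write $\mathsf e_i$ for the standard basis. Call $\mathsf e_1,\dots,\mathsf e_n$ the \emph{directions of the first kind}, and $\mathsf e_i-\mathsf e_{i'}$, for distinct $i,i'\ge3$, the \emph{directions of the second kind}.

A \emph{laminate} from $S$ is a martingale $S_j=S_{j-1}+z_j\Xi_j$, $1\le j\le J$, on a finite probability space, with $S_0=S$ and $\cM^-(S_J)\le0$. Here the $z_j$ are real random variables, and the $\Xi_j$ are fixed directions of either kind. Let $W$ be the sum of the increments of the second kind. We have $Q(\mathsf e_i)=0$, and $Q(\Xi)=|\Xi|^2$ for directions of the second kind. By orthogonality of martingale increments,
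\begin{equation}\label{eq-cost}
\mathbb E\,Q(S_J)=Q(S)+\mathbb E|W|^2.
\end{equation}

\begin{lemma}\label{lem-laminate}
There are $\alpha>0$, $\nu\in(1/m,1)$, and a laminate from $\bar S=(2\alpha,0,\nu,\dots,\nu)$ with $\mathbb E|W|^2<m\nu(1-\nu)$.
\end{lemma}

\begin{proof}
Let $\Phi(S)$ be the infimum of $\mathbb E\,Q(S_J)$ over all laminates from $S$. One large step $\pm t(\mathsf e_3-\mathsf e_4)$ is a laminate, and $\Phi\ge Q$. So $\Phi$ is finite. It is positively homogeneous of degree two and symmetric in the last $m$ coordinates. By concatenation of laminates, it is convex along each direction of either kind. In particular it is continuous. Also,
\begin{equation}\label{eq-Schur}
\text{moving $(S_3,\dots,S_n)$ towards its mean does not increase $\Phi(S)$.}
\end{equation}
In \eqref{eq-Schur} the subscripts denote coordinates, and the vector is replaced by a convex combination of itself and the constant vector with the same sum. The new vector is majorized by the old one. By the Hardy--Littlewood--P\'olya lemma, it is reached in finitely many steps, each a convex combination of a vector and one of its transpositions. This proves \eqref{eq-Schur}.

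Take $k,l,S^*$ from Lemma \ref{lem-Cordes}(c), and put $\mu_+=\Theta/k$, $\mu_-=1/l$ and $\mu=\mu_++\mu_-$. Then $\Phi\le Q(S^*)<0$ at every permutation of $S^*$. Since $k,l\ge2$,
\[
(\tr S^*)^2>k\mu_+^2+l\mu_-^2\ge\mu^2.
\]
Let $B$ have $k+1$ entries $\mu_+$, including the first two, and $l-1$ entries $-\mu_-$. Then
\[
q:=\frac{\tr B}\mu=\frac{\tr S^*}\mu+1>2.
\]
The last $m$ entries of $B$ have the sum $H=\tr S^*-\mu_++\mu_->0$.

We claim that $\Phi(B)<0$. Lowering a positive entry of $B$ by $\mu$ gives a permutation of $S^*$. If $B'=B+O(s)$, $0<t=O(s)$, and $i$ is the index of a positive entry, convexity and continuity give
\[
\Phi(B'+t\mathsf e_i)-\Phi(B')\ge\frac t\mu\{\Phi(B')-\Phi(B'-\mu\mathsf e_i)\}\ge\frac t\mu\{\Phi(B)-Q(S^*)\}-o(s)
\]
as $s\downarrow0$. One at a time, raise the first two entries of $B$ by $s\mu_+$ and the other positive entries by $sH/(k-1)$. The total increase is $s\tr B$. The resulting vector $B^s$ is obtained from $(1+s)B$ by a move as in \eqref{eq-Schur}. Therefore
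\[
(1+s)^2\Phi(B)\ge\Phi(B^s)\ge\Phi(B)+sq\{\Phi(B)-Q(S^*)\}-o(s).
\]
It follows that $(q-2)\Phi(B)\le qQ(S^*)<0$, as claimed.

The function $\varphi(s_1,s_2)=\Phi(s_1,s_2,H/m,\dots,H/m)$ is separately convex. By \eqref{eq-Schur}, applied to $B$ and to multiples of permutations of $S^*$, it is negative at
\[
(\mu_+,\mu_+),\qquad(\mu_+,-\mu_-),\qquad(-\mu_-,\mu_+),\qquad(-t\mu_-,-t\mu_-),
\]
where $t=H/(\tr S^*+2\mu_-)\in(0,1)$. Hence it is negative, in turn, at $(\mu_+,0)$, $(-t\mu_-,\mu_+)$, $(-t\mu_-,0)$ and $(0,0)$. So, for $\alpha=0$ and $\nu=1/m$,
\[
\Phi(\bar S)-Q(\bar S)<1-1/m=m\nu(1-\nu).
\]
The inequality between the outer terms persists for nearby $\alpha$ and $\nu$. Now use \eqref{eq-cost}.
\end{proof}

\begin{prop}\label{prop-high}
Let $n\ge6$, let $Y$ be the round sphere $S^m$, and let $\alpha,\nu$ be as in Lemma \ref{lem-laminate}. There are $E<m\nu(1-\nu)$ and $C_0$ with the following property. For every $\eta>0$ and every compact interval of values of $\ell$, there is a cell with $A_{12}=0$ such that, for these $\ell$,
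\begin{enumerate}[(a)]
\item $|W_1|\le C_0$ and $|W_2|+|\dv_YW_1|+|\dv_YW_2|\le\eta$;
\item $\fint_Y|W_1|^2\le E$ for every $\zeta\in\T^2$;
\item $\alpha\av{A_{11}}+\nu\av{\tr(A|_{TY})}+\av{A:W_1}\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the laminate of Lemma \ref{lem-laminate}, and fix $E$ between $\mathbb E|W|^2$ and $m\nu(1-\nu)$. Represent the $z_j$ as step functions $z_j(\theta_1,\dots,\theta_j)$ on $\T^J$ with zero mean in $\theta_j$. Put $Z=\sum z_j\Xi_j$. There is a diagonal step function $A_0(\theta)$, with entries in $[\lambda,\Lambda]$, such that $A_0:(\bar S+Z)\le0$.

Replace $z_j$ and $A_0$ by their Fej\'er means of high order. They become trigonometric polynomials with the same bounds and the same zero means. The norm of $W$ in $L^2$ does not increase, and $(A_0:(\bar S+Z))^+$ is as small as we wish in $L^n(\T^J)$.

Let $y_3,\dots,y_n$ be stereographic coordinates on $Y$, and let $e_3,\dots,e_n$ be the normalized coordinate fields. Let $\chi(y)$ be a cutoff with compact support in the chart, equal to $1$ outside a set of small measure. For a large integer $K$, define the phases
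\[
\phi_j=\begin{cases}
K\zeta_i+y_3,&\Xi_j=\mathsf e_i,\ i\le2,\\
y_i,&\Xi_j=\mathsf e_i,\ i\ge3,\\
\zeta_1+y_s,&\Xi_j=\mathsf e_i-\mathsf e_{i'},\ \text{for some }s\ge3\text{ with }s\ne i,i'.
\end{cases}
\]
Substitute $\theta_j=N_j\phi_j$, where the integers $N_1\ll\dots\ll N_J$ are chosen successively. Then $\chi z_j$ is a finite sum of terms $\beta e^{\mathrm iN\phi_j}$. In each, $N$ is a nonzero multiple of $N_j$, and the smooth amplitude $\beta$ does not depend on $N_j,\dots,N_J$. We define $U$ and $\Gamma$ as the real parts of the sums of the following contributions.

If $\Xi_j$ is of the first kind, the term contributes $-\beta e^{\mathrm iN\phi_j}/(N|\D\phi_j|)^2$ to $U$. Its Hessian is $\beta e^{\mathrm iN\phi_j}(\Xi_j+O(1/K))+O(1/N)$.

If $\Xi_j$ is of the second kind, then $\Xi_j\D y_s=0$. The map $\Xi'\mapsto\Xi'\D y_s$ from trace-free symmetric endomorphisms to $TY$ is onto. So we can choose a smooth such $\Xi'$, supported in the support of $\chi$, with $\mathrm i\,\Xi'\D y_s=-\dv_Y(\beta\Xi_j)$. The term contributes
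\[
\frac{e^{\mathrm iN\phi_j}}{\mathrm iN}\Big(\beta\Xi_j+\frac{\Xi'}N\Big)
\]
to $\Gamma$. The divergence of this field is $e^{\mathrm iN\phi_j}\dv_Y\Xi'/(\mathrm iN^2)$. It contributes $\beta e^{\mathrm iN\phi_j}\Xi_j+O(1/N)$ to $W_1$, and $O(1/N)$ to $W_2$, $\dv_YW_1$ and $\dv_YW_2$.

Consequently, up to uniformly small errors,
\[
W_1=\chi W(\theta),\qquad W_1+D^2U=\chi Z(\theta),
\]
and (a) holds. Put $A=\chi A_0(\theta)+(1-\chi)\lambda I$.

Every phase is linear and nonconstant in $y$. By the Riemann--Lebesgue lemma, the integral over $Y$ of a continuous function of $(y,\theta)$ approaches the integral of its mean over $\T^J$, uniformly in $\zeta$. This gives (b). It also shows that $(A:(\bar S+W_1+D^2U))^+$ is small in $L^n(\cN)$. By Lemma \ref{lem-mean}, we can arrange that $\av{A:(\bar S+W_1)}\le\alpha\lambda$. This implies (c).
\end{proof}

\subsection{Collapsed metrics}

Let $a,h$ be smooth positive functions on a compact interval $I$. On $I\times\R^{b-1}\times Y$ consider
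\[
g^0_\ve=dr^2+h(r)^2dx^2+\ve^2a(r)^2g_Y.
\]
We use orthonormal frames that begin with $e_1=\p_r$ and $e_2=h^{-1}\p_x$. The base block $\Ric^0_{ij}$, $i,j\le b$, of the Ricci tensor does not depend on $\ve$. Neither does the Hessian $D_0^2u_0$ of a function $u_0(r,x)$. The substitution
\[
\zeta_1=\frac1\ve\int\frac{dr}a,\qquad\zeta_2=\frac x\ve,\qquad\ell=\frac ha
\]
gives $g_\ve^0=\ve^2a^2\hat g_\ell$. It lets us regard the fields of a cell as fields on this manifold. Let $\bar\fc$ be the matrix $\fc$ with the entry $\fc_{11}$ replaced by its volume average, taken over $\cN$ if $b=1$ and over $Y$ if $b=2$.

\begin{prop}\label{prop-collapse}
Let $\varrho(r)$ be smooth with support in the interior of $I$. Suppose that $\Ric^0_{ij}-\varrho^2\bar\fc_{ij}$ is positive definite on $\supp\varrho\times\cN$. For small $\ve$ there is a metric $g_\ve=(1+O(\ve))g_\ve^0$ that equals $g^0_\ve$ outside $\supp\varrho$ and has $\Ric>0$ on $\supp\varrho$. Moreover, let $u_0$ be a function of $r$ plus a multiple of $x$, and let $V$ be smooth on $I\times\cN$. Then
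\begin{equation}\label{eq-Hess}
D^2_{g_\ve}(u_0+\ve^2a^2V)=D_0^2u_0+\varrho\sum_{i\le b}(e_iu_0)W_i+D^2_{\hat g_\ell}V+O(\ve).
\end{equation}
\end{prop}

Here frames for $g_\ve$ are obtained from frames for $g_\ve^0$ by the positive symmetric isometry between the two metrics, which is $I+O(\ve)$.

\begin{proof}
First consider
\[
g'=dr^2+h^2dx^2+\ve^2a^2g_Y(e^{2\ve a\varrho\Gamma}\,\cdot\,,\cdot).
\]
Since $\Gamma$ is trace-free, the volume form of the fibres is unchanged. Also,
\[
\Pi_i=\delta_{i1}(a'/a)I+\varrho W_i+O(\ve),
\]
and this can be differentiated along $Y$. Near a point with $r=r_0$, the metric $(\ve a(r_0))^{-2}g'$ is $O(\ve)$-close to $\hat g_{\ell(r_0)}$ in $C^2$. From this and \eqref{eq-fibred}, the blocks of $\Ric_{g'}$ are
\begin{align*}
\text{base:}&\quad\Ric^0_{ij}-\varrho^2\tr(W_iW_j)+O(\ve),\\
\text{mixed:}&\quad(\ve a)^{-1}\{\varrho\dv_YW_i+O(\ve)\},\\
\text{fibre:}&\quad(\ve a)^{-2}\{\Ric_Y+O(\ve)\}.
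\end{align*}
The fibre block is positive, and its Schur complement is $\Ric^0_{ij}-\varrho^2\fc_{ij}+O(\ve)$.

It remains to average $\fc_{11}$. Let $\Ric'$ be the linearization of the Ricci tensor at $\hat g_\ell$, and put $w=\fc_{11}-\bar\fc_{11}$. We find a symmetric tensor $\mathsf k$ on $\cN$, smooth in $\ell$, such that the base block of $\Ric'(\mathsf k)$ is $w\,e_1\otimes e_1$.

If $b=1$, take $\mathsf k=2\sigma\hat g$. Then $\Ric'(\mathsf k)_{11}=-(n-1)e_1^2\sigma-\La_Y\sigma$. This can be made equal to $w$, because $w$ has zero average.

If $b=2$, take $\mathsf k=\diag(2\sigma_1,2\sigma_2,0,\dots,0)$. Then
\[
\Ric'(\mathsf k)_{12}=0,\qquad\Ric'(\mathsf k)_{ii}=-e_2^2\sigma_1-e_1^2\sigma_2-\La_Y\sigma_i\quad(i=1,2).
\]
Solve $-\La_Y\sigma=w$ on each fibre, then solve $\La_\cN\sigma_2=-e_2^2\sigma$, and put $\sigma_1=\sigma_2+\sigma$.

Now let $g_\ve=g'+\ve^4a^4\varrho^2\mathsf k$. After the rescaling above, the new term is of order $\ve^2$ in $C^2$. So, in orthonormal frames, it changes the Ricci tensor by $\varrho^2\Ric'(\mathsf k)+O(\ve)$. The expansions of the mixed and fibre blocks remain valid, and the Schur complement becomes $\Ric^0_{ij}-\varrho^2\bar\fc_{ij}+O(\ve)$. This is positive for small $\ve$.

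Formula \eqref{eq-Hess} for $g'$ follows from the expression for $\Pi_i$ and the same rescaling. The new term changes the connection only by $O(\ve)$.
\end{proof}

Let $A_r$ be a smooth family of admissible fields on $\cN$. Suppose that, for each $r$ and with the mean belonging to $A_r$,
\begin{equation}\label{eq-eff}
\Big\langle A_r:\Big(D_0^2u_0+\varrho\sum_{i\le b}(e_iu_0)W_i\Big)\Big\rangle=0.
\end{equation}
Then we can choose $V$ in \eqref{eq-Hess} so that $A_r:D^2(u_0+\ve^2a^2V)=O(\ve)$. Let $\xi=x$ if $b=2$, and $\xi=r$ if $b=1$. As $\ve\to0$, $|\D\xi|$ is bounded below and $D^2\xi$ is bounded. So $e^{C\xi}$ is a strict subsolution for a constant $C$ independent of $\ve$. We solve a Dirichlet problem for the error and use this barrier. In any smooth domain where $r$ and $x$ stay in fixed bounded ranges, we obtain an exact solution
\begin{equation}\label{eq-exact}
A_r:D^2u=0,\qquad u=u_0+O(\ve).
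\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-fail} for $n\le5$]
Let $a=r^{1/2}$, so that $\Ric^0_{11}=m/(4r^2)$. Let $0\le\varrho\le1/r$ be supported in $(2,8)$ and equal to $1/r$ on $[3,7]$. Take the cell of Proposition \ref{prop-low}, with $\eta<m/4$ and $\alpha$ large. Then Proposition \ref{prop-collapse} applies on $I=[1,9]$.

We extend the metric to $\R^n$. For $r\ge9$, keep $g_\ve^0$. For $r\le1$, use $dr^2+\ve^2r\,g_{Y}(r)$, where $g_Y(r)$ runs along the path to the round metric as a fixed smooth function of $(\log r)/L$, for $e^{-L}\le r\le1$. By \eqref{eq-fibred}, the radial Ricci curvature is $r^{-2}(m/4+O(1/L))$, and the mixed block is $O(1/(L\ve r^{3/2}))$. For small $\ve$, the fibre block is at least $c/(\ve^2r)$. So $\Ric>0$ if $L$ is large and then $\ve$ is small. For $r\le e^{-L}$, replace $\ve r^{1/2}$ by a smooth concave function that equals $r$ near $0$. The result is a smooth complete metric with $\Ric\ge0$.

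On $[3,7]$ take $A_r=A$ and $u_0=\psi(r)$, with $\psi(3)=0$ and $\psi'(3)=1$. Equation \eqref{eq-eff} is
\[
r\av{A_{11}}\psi''+\big\{\tfrac12\av{\tr(A|_{TY})}+\av{A:W_1}\big\}\psi'=0.
\]
Thus $\psi'>0$ and $\psi''\ge\alpha'\psi'/r$, where $\alpha'=\alpha/\Lambda-m/2$. Hence
\[
\psi(5)\le2\psi'(5),\qquad\psi(5.4)\ge0.2\,\psi'(5.2)\ge0.2\,(1.04)^{\alpha'}\psi'(5).
\]
Take $x_0$ with $r=5$, and $R=\frac12$. For small $\ve$, the solution \eqref{eq-exact} is positive in $B_{2R}(x_0)$, and $B_R(x_0)$ contains a point with $r=5.4$. The ratio $\sup_{B_R}u/u(x_0)$ exceeds $C_*$ if $\alpha$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fail} for $n\ge6$]
Take $\alpha,\nu,E$ from Proposition \ref{prop-high}. Let $a=r^\nu$, and let
\[
h(r)=1-\sigma\int_1^rs^{-m\nu}e^{-1/(s-1)}\,ds\quad\text{for }r>1,\qquad h(r)=1\quad\text{for }r\le1.
\]
Since $m\nu>1$, we can fix $\sigma>0$ so small that $\frac12\le h\le1$ and, for $r>1$,
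\[
\Ric^0_{11}=\frac{m\nu(1-\nu)}{r^2}-\frac{h''}h\ge\frac{E+c}{r^2},\qquad\Ric^0_{22}=-\frac{(a^mh')'}{a^mh}>0,\qquad\Ric^0_{12}=0.
\]
On $\R^{m+1}\times\R$ consider $dr^2+h^2dx^2+a_\ve^2g_{S^m}$. Here $a_\ve$ is smooth and concave, equals $r$ near $0$, and equals $\ve a$ for $r\ge\frac12$. Since $0<a_\ve'\le1$, $a_\ve''\le0$ and $h'\le0$, the Ricci curvature along the spheres is nonnegative too. So this metric is complete with $\Ric\ge0$.

Let $R$ be large. Let $0\le\varrho\le1/r$ be supported in $(2,3R+1)$ and equal to $1/r$ on $[3,3R]$. Take the cell of Proposition \ref{prop-high} for the values of $\ell=h/a$ on $I=[1,3R+1]$. By (a) and (b) there, $\bar\fc_{11}\le E+O(\eta^2)$, and the other entries of $\bar\fc$ are $O(\eta)$. So Proposition \ref{prop-collapse} applies if $\eta$ is small in terms of $R$. It gives a complete metric with $\Ric\ge0$.

Put $\bar\lambda=(\lambda+\Lambda)/2$. Fix a smooth $\beta(r)\not\equiv0$, supported in $(1,2)$, with $0\le\beta\le(\Lambda-\lambda)/2$. Define
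\[
A_r=(1-r\varrho)\bar\lambda I+r\varrho A-\beta\,(e_1\otimes e_2+e_2\otimes e_1).
\]
This field is admissible. Let $u_0=x+\psi(r)$, with $\psi=0$ on $[0,1]$. The only nonzero entries of $D_0^2x$ are $(D^2_0x)_{12}=(D^2_0x)_{21}=-h'/h^2$. Writing $A$ for $A_r$, equation \eqref{eq-eff} becomes $\av{A_{11}}\psi''+\mathfrak b\psi'=\mathfrak s$, where
\begin{align*}
\mathfrak b&=\frac{h'}h\av{A_{22}}+\frac\nu r\av{\tr(A|_{TY})}+\varrho\av{A:W_1},\\
\mathfrak s&=-\frac{2\beta h'}{h^2}-\frac\varrho h\av{A:W_2}.
\end{align*}

On $[1,2]$ the equation does not depend on $R$ or $\eta$, and $\mathfrak s\ge0$ is not identically zero. So $\psi'\ge0$ there, and $\psi'(2)>0$. On $[2,3]$ we have $|\mathfrak b|\le C$, independently of $R$ and $\eta$. On $[3,3R]$, Proposition \ref{prop-high}(c) and $h'\le0$ give $\mathfrak b\le-\alpha\av{A_{11}}/r$. Finally, $|\mathfrak s|\le C\eta$ for $r\ge2$. Variation of constants shows that, if $\eta$ is small in terms of $R$,
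\[
\psi'(r)\ge c_1r^\alpha\quad\text{on }[2,3R],
\]
with $c_1>0$ independent of $R$.

Let $x_0$ be the point $r=x=0$. For small $\ve$, the closed ball of radius $2R$ about $x_0$ lies in $\{r<3R,\ |x|<5R\}$. For $r\le1$ we have $V=0$, and $u_0=x$ has zero Hessian. So the construction of \eqref{eq-exact} extends over this part as well. Add $5R+1$ to the solution. It is then positive in $B_{2R}(x_0)$, and
\[
u(x_0)\le5R+2,\qquad\sup_{B_R(x_0)}u\ge\psi(R/2)\ge cR^{1+\alpha}.
\]
The ratio exceeds $C_*$ for large $R$.
\end{proof}

\end{document}
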